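\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mob}{M\ddot{o}b}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\id}{id}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}
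\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Two-dimensional conformal nets with bounded central charge and a uniform gap form a compact space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kontsevich and Soibelman conjectured that the unitary two-dimensional conformal field theories whose central charge is bounded above, and whose lowest non-zero scaling dimension is bounded below, form a compact moduli space.
We prove this for conformal nets with the split property, in a Gromov--Hausdorff topology defined by the correlation functions of bounded local observables.
The main step shows that the vacuum approaches a product state on distant regions, in norm, at a rate which depends only on the central charge and the gap.
We also bound the number of light operators with bounded four-point functions.
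Rationality, supersymmetry and modular invariance are not assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Unitary \emph{chiral} conformal field theories satisfy strong finiteness properties.
Building on \cite{CKLW18}, Henriques and Tener \cite{HT25} attached a unitary vertex operator algebra to each chiral conformal net with finite-dimensional $L_0$-eigenspaces, and suggested that this last hypothesis is automatic.
They confirmed this in \cite{HT26}, as part of a programme aimed at full conformal field theories.
The split property of chiral nets had been shown to be automatic in \cite{MTW18}.

For \emph{full} theories, which depend on both light-cone coordinates, these finiteness statements are false \cite[\S6]{MTW18}.
Scaling dimensions need no longer be integers, and they can accumulate at zero.
There are two familiar ways in which a sequence of full theories degenerates:
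\begin{itemize}
\item\underline{The central char}g\underline{e diver}g\underline{es}:
The number of {\bf degrees of freedom} grows, as it does for the tensor powers of a fixed theory.
\item\underline{The }g\underline{a}p\underline{ closes}:
The {\bf lowest non-zero scaling dimension} tends to zero, as it does for a sigma model whose target becomes large.
\end{itemize}
Kontsevich and Soibelman \cite[\S2]{KS01} conjectured that the moduli space becomes compact once these two possibilities are excluded.
Their model was Gromov's compactness theorem, with the central charge playing the role of the dimension, and the gap that of the inverse square of the diameter.
Gromov's theorem also needs a lower bound on the Ricci curvature, so the conjecture predicts that conformal invariance supplies a substitute for it.
The conjecture is one of the grounds for expecting the string landscape to be finite \cite{AD06}.

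We work with two-dimensional conformal nets \cite{KL04} (Definition~\ref{def: net}).
Such a net assigns a von Neumann algebra $\cA(O)$ to each diamond $O$ in the Lorentzian cylinder.
It has a vacuum vector $\Omega$, a vacuum state $\omega$, central charges $c,\bar c$, and a Hamiltonian $D=L_0+\bar L_0$.
Its \emph{gap} is the bottom of the spectrum of $D$ on $\Omega^\perp$.
Let
\[
\fM(C,\eps):=\big\{\text{split nets with } c+\bar c\le C \text{ and } \gap\ge\eps\big\}\big/\text{isomorphism}.
\]
Every net whose partition function $\mathrm{tr}(e^{-tD})$ converges for all $t>0$ is split.
We call two nets close if their local observables of norm at most one can be matched so that the correlation functions nearly agree, uniformly over all these observables (Definition~\ref{def: metric}).

\begin{thmalpha}\label{thm: A}
For all $C,\eps>0$, the space $\fM(C,\eps)$ is a compact metric space. The central charges are continuous functions on it.
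\end{thmalpha}

This is Theorem~\ref{thm: compact}.
It rests on the following estimate, proven in Theorem~\ref{thm: uniform split}.

\begin{thmalpha}\label{thm: B}
A two-dimensional conformal net with hyperfinite local algebras and a non-zero gap is split.
Moreover, given $C,\eps,\delta>0$, a diamond $O$, and a point $p$ of its causal complement, there is a diamond $N\ni p$ such that
\[
\|\omega-\omega\otimes\omega\|\le\delta\qquad\text{on }\cA(O)\otimes\cA(N)
\]
for every $\cA\in\fM(C,\eps)$.
\end{thmalpha}

A gap by itself only controls $\omega(xy)-\omega(x)\omega(y)$ for one product $xy$ at a time.
Theorem~\ref{thm: B} controls arbitrarily long sums of products, and this limits the number of fields that a theory can have (Theorem~\ref{thm: counting}):

\begin{thmalpha}\label{thm: C}
Given $C,\eps,E,K>0$ and a diamond $O$, there is a number $n_0$ with the following property.
Let $\cA\in\fM(C,\eps)$, and let $\Phi_1,\ldots,\Phi_n$ be self-adjoint operators affiliated with $\cA(O)$ such that the vectors $\Phi_i\Omega$ are orthonormal and
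\[
\langle\Phi_i\Omega,D\,\Phi_i\Omega\rangle\le E,\qquad \|\Phi_i^2\Omega\|^2\le K.
\]
Then $n\le n_0$.
\end{thmalpha}

Typically the $\Phi_i$ are smeared primary fields. The last condition then bounds their four-point functions.

The conjecture of \cite{KS01} is phrased for Segal's axioms, and we should say exactly how much of it we prove.
We prove compactness, for nets, in the topology described above.
We do not construct the real analytic structure that is also predicted there, and we do not show that modular invariance passes to limits.
Nor do we claim that a limit of nets with discrete spectrum has discrete spectrum, or that the constant $K$ can be removed from Theorem~\ref{thm: C}.
Physical arguments indicate that these last two statements are false.
Near a singular point of their moduli space, K3 sigma models grow a long throat and develop a continuum above a non-zero gap \cite{SW99,LSSWY17}.
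The axioms of conformal nets leave room for such limits.

To our knowledge, no general compactness theorem for full conformal field theories was previously available.
Roggenkamp and Wendland \cite{RW04} defined a notion of convergence and studied it in examples, and Soibelman \cite{So25} developed the analogy with metric geometry.
Hellerman and Schmidt-Colinet \cite{HSC11} used modular invariance to bound the number of states when $c+\bar c<48$ and there are no relevant operators.
Ooguri and Wang \cite{OW24} analysed the complementary regime, in which the gap closes.
The closest rigorous results are the chiral ones of \cite{MTW18,HT26}.
Their proofs isolate the vacuum by averaging over rotations.
In a full theory that average retains every scalar field, so we proceed differently.

The proof of Theorem~\ref{thm: B} has two main steps.
The first provides the substitute for a Ricci bound.
We show that the restriction of $\omega$ to $\cA(O)\vee\cA(N)$ becomes insensitive to the position of $N$ as $N$ shrinks to a point, uniformly over all nets of bounded central charge.
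Otherwise, an ultraproduct of nets would contain observables localised in $O\cup\{p\}$ which change when $p$ moves.
We rule these out using locality and positivity of energy.
For random walks, the analogous statement is the Liouville property, and the overall plan resembles Salez's proof that sparse expanders have negative curvature \cite{Sa22}.

In the second step, we take a matrix algebra $F\subset\cA(N)$ and purify the vacuum state of $\cA(O)\otimes F$.
We show that the canonical purification has energy bounded in terms of the central charge, whatever the size of $F$.
By the first step, this vector is almost invariant under the modular group of $O$.
The energy bound upgrades this to almost invariance under the M\"obius group, and the gap then forces the vector to be almost a product vector.

The paper is arranged as follows.
Section~\ref{sec: nets} contains background on two-dimensional conformal nets, and Section~\ref{sec: ultra} constructs their ultraproducts.
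Sections~\ref{sec: point} and~\ref{sec: energy} carry out the two steps above, and Section~\ref{sec: split} combines them.
In Section~\ref{sec: moduli} we define the moduli space and prove Theorems~\ref{thm: A} and~\ref{thm: C}.

\section{Two-dimensional conformal nets}\label{sec: nets}

\subsection{Nets on the cylinder}

The \emph{cylinder} is $\cE:=\bbR^2/\bbZ(2\pi,-2\pi)$, with light-cone coordinates $(u,v)$.
Two points are \emph{spacelike} if they have lifts satisfying $0<u'-u<2\pi$ and $-2\pi<v'-v<0$.
A \emph{diamond} is the image of a product $O=(u_1,u_2)\times(v_1,v_2)$ of intervals of length less than $2\pi$.
Its \emph{causal complement} is the diamond $O':=(u_2,u_1+2\pi)\times(v_2-2\pi,v_1)$.
We write $X\Subset Y$ if the closure of $X$ is a compact subset of $Y$.

Two copies of the universal cover of $\Diff(S^1)$ act on the coordinates $u$ and $v$.
Let $\Conf$ be the resulting group of transformations of $\cE$, and let $\Mob_2\subset\Conf$ be the subgroup coming from the two M\"obius groups.
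The group $\Conf$ acts transitively on pairs of diamonds with spacelike closures.

\begin{defn}\label{def: net}
A \emph{two-dimensional conformal net}, or simply a \emph{net}, consists of:
\begin{itemize}
\item A Hilbert space $H_0$ with a unit vector $\Omega$.
\item A strongly continuous unitary representation $U$ of $\Mob_2$ whose fixed vectors are $\bbC\Omega$. The generators $L_0$ and $\bar L_0$ of the translations of $u$ and of $v$ are positive.
\item An extension of $U$ to a strongly continuous projective representation of $\Conf$. We write $\alpha_\gamma:=\Ad U(\gamma)$.
\item A von Neumann algebra $\cA(O)\subset B(H_0)$ for each diamond. These algebras increase with $O$, commute for spacelike diamonds, and together have $\Omega$ as a cyclic vector. We have $\alpha_\gamma(\cA(O))=\cA(\gamma O)$, and $\alpha_\gamma$ is the identity on $\cA(O)$ whenever $\gamma$ is the identity on $O$.
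\end{itemize}
An isomorphism of nets is a unitary which intertwines all of these data.
\end{defn}

We put $\omega:=\langle\Omega,\,\cdot\,\Omega\rangle$, $D:=L_0+\bar L_0$, and $\tau_t:=\Ad e^{itD}$.
The kernel of $D$ is $\bbC\Omega$.
For an open set $X\subset\cE$, we put $\cA(X):=\bigvee_{O\subset X}\cA(O)$.
The chiral nets of \cite{HT25} are the special case $\bar L_0=0$.

The following consequences of the axioms are standard \cite{BGL93}, \cite[\S2]{KL04}.
The algebras $\cA(O)$ are factors, of type III unless $H_0=\bbC$, and they generate $B(H_0)$.
The vacuum is cyclic and separating for each of them (Reeh--Schlieder).
We have $\cA(O')=\cA(O)'$ (Haag duality), and
\begin{equation}\label{eq: continuity}
\bigvee_{O_0\Subset O}\cA(O_0)=\cA(O)=\bigcap_{O_1\Supset O}\cA(O_1).
\end{equation}
The modular operator of $(\cA(O),\Omega)$ is geometric (Bisognano--Wichmann):
\begin{equation}\label{eq: BW}
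\Delta_O^{it}=U(\Lambda_O(t)).
\end{equation}
Here, for $O=I\times J$, the group $\Lambda_O(t)\subset\Mob_2$ is the flow of a vector field $k(u)\partial_u+\bar k(v)\partial_v$, where the zeros of $k$ and $\bar k$ modulo $2\pi$ are the endpoints of $I$ and of $J$, respectively.

\subsection{The stress-energy tensor}

\begin{defn}
A \emph{bump flow} in the diamond $I\times J$ is the flow of a vector field $\chi(u)^2\partial_u$ or $\chi(v)^2\partial_v$. Here $\chi$ is a smooth real $2\pi$-periodic function whose support is contained in $I+2\pi\bbZ$, respectively in $J+2\pi\bbZ$.
\end{defn}

A bump flow in $O$ fixes $O'$ pointwise, and commutes with all bump flows in $O'$.

Assume that $H_0$ is separable.
For $f$ smooth, real and periodic, let $T(f)$ be the self-adjoint generator of the flow of $f(u)\partial_u$, normalised by $\omega(T(f))=0$. Define $\bar T(f)$ in the same way using $v$.
These operators form direct integrals of unitary lowest weight representations of the Virasoro algebra, with central charges $c$ and $\bar c$ (see \cite[\S2]{KL04} and \cite{Ca04}).
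We shall use the following facts about such representations, and their analogues for $\bar T$.
The constants $B$, $B_\gamma$, $B_\chi$ depend on the net only through an upper bound for $c+\bar c$.
\begin{enumerate}[(E1)]
\item \cite{GW85,TL99} We have $\|T(f)\xi\|\le B\|f\|_{C^3}\|(1+D)\xi\|$ and $\|(1+D)U(\gamma)\xi\|\le B_\gamma\|(1+D)\xi\|$.
Integrating the first inequality along the straight path from $\id$ to $\gamma$ shows that, for a suitable choice of phases,
\[
\big\|(U(\gamma)-1)(1+D)^{-1}\big\|\to0\qquad\text{as }\gamma\to\id,
\]
uniformly over nets of bounded central charge.
\item \cite{FH05} The generator of a bump flow satisfies $T(\chi^2)\ge-B_\chi$.
\item \cite{FH05} Let $x$ be a M\"obius coordinate identifying the circle $\bbR/2\pi\bbZ$, minus a point, with $\bbR$. Let $P\ge0$ generate the translations of $x$. If $\gamma$ is a compactly supported diffeomorphism of the $x$-line and $\gamma'=\chi^{-2}$, then
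\[
\langle U(\gamma)\Omega,P\,U(\gamma)\Omega\rangle=\frac{c}{12\pi}\int\chi'(x)^2\,dx.
\]
\end{enumerate}

\subsection{The split property}

\begin{defn}
A net is \emph{split} if, for all diamonds $O,N$ with spacelike closures, multiplication extends to an isomorphism of von Neumann algebras $\cA(O)\otimes\cA(N)\to\cA(O)\vee\cA(N)$.
A net is \emph{hyperfinite} if $H_0$ is separable and each $\cA(O)$ is generated by an increasing sequence of unital matrix subalgebras.
\end{defn}

A net is split as soon as $e^{-tD}$ is trace class for all $t>0$, by the argument of \cite{BDF87}.
The next two lemmas adapt known arguments from \cite{BDL90} and \cite{BDF87}.

\begin{lem}\label{lem: split compact}
If $\cA$ is split, then $x\mapsto e^{-D}x\Omega$ is continuous from the unit ball of $\cA(O)$, with the weak topology, to $H_0$ with the norm topology. Moreover, $\cA$ is hyperfinite.
\end{lem}

\begin{proof}
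Pick $O_1\Supset O$, and let $\Delta$ and $J$ be the modular operator and conjugation of $\cA(O_1)$.
Let $x_i\to0$ weakly in the unit ball of $\cA(O)$.
Then $x_i^*\otimes Jx_i^*J\to0$ weakly in $\cA(O)\otimes\cA(O_1')$, and so
\[
\|\Delta^{1/4}x_i\Omega\|^2=\omega(x_i^*\,Jx_i^*J)\to0.
\]
Let $q_R$ be the spectral projection of $\log\Delta$ for $[-R,\infty)$. It follows that $q_Rx_i\Omega\to0$ for every $R$.
By \eqref{eq: BW}, $\log\Delta$ is a linear combination of M\"obius generators, so $(\log\Delta)e^{-D}$ is bounded.
Hence $\|e^{-D}(1-q_R)\|=O(1/R)$, and $e^{-D}x_i\Omega\to0$.

The image of the unit ball is therefore a compact total subset of $H_0$, so $H_0$ is separable.
The split property provides a type I factor between $\cA(O_0)$ and $\cA(O_1)$ whenever $O_0\Subset O_1$.
By \eqref{eq: continuity}, $\cA(O)$ is generated by an increasing sequence of type I factors, and is thus hyperfinite.
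\end{proof}

\begin{lem}\label{lem: criterion}
Let $O,N$ be diamonds with spacelike closures, and let $\mathfrak a\subset\cA(O)$ and $\mathfrak b\subset\cA(N)$ be weakly dense unital $*$-subalgebras.
Suppose that the GNS representations of the states $\omega$ and $\omega\otimes\omega$ of the algebraic tensor product $\mathfrak a\odot\mathfrak b$ are not disjoint. Then $\cA$ is split.
\end{lem}

\begin{proof}
The two representations generate $\cA(O)\vee\cA(N)$ and $\cA(O)\otimes\cA(N)$.
The latter is a factor, so there is a normal homomorphism $\pi:\cA(O)\vee\cA(N)\to\cA(O)\otimes\cA(N)$ with $\pi(xy)=x\otimes y$.
Let $e\neq0$ be the central projection such that $\ker\pi=\{z:ez=0\}$.
The vacuum is separating for $\cA(O)\vee\cA(N)$, so $\omega(e)>0$.

Pick $O_0\Subset O$ and $N_0\Subset N$, and let $z\ge0$ be an element of $\cA(O_0)\vee\cA(N_0)$ with $\pi(z)=0$.
For small $t$ we have $\pi(\tau_t(z))=(\tau_t\otimes\tau_t)(\pi(z))=0$, and so $\langle e\Omega,e^{itD}z\Omega\rangle=0$.
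As $D\ge0$, this holds for all $t$.
Averaging over $t$ gives $\omega(e)\omega(z)=0$, and hence $z=0$.
This proves the split property for the pair $(O_0,N_0)$. All other pairs follow by covariance.
\end{proof}

We shall check the hypothesis of Lemma~\ref{lem: criterion} using the fact that disjoint states of a $C^*$-algebra are at distance $2$.

\section{Ultraproducts of nets}\label{sec: ultra}

Throughout this section, $\cA_n$ is a sequence of nets on separable Hilbert spaces with $c_n+\bar c_n\le C$, and $\cU$ is a free ultrafilter on $\bbN$.
Their ultraproduct will be an object of the following kind.

\begin{defn}\label{def: system}
A \emph{covariant system} consists of a Hilbert space $K$, a strongly continuous projective unitary representation $U$ of $\Conf$ on $K$, and a von Neumann algebra $\cM(X)\subset B(K)$ for every open set $X\subset\cE$, such that:
\begin{itemize}
\item $\cM(X)$ increases with $X$, and $\alpha_\gamma(\cM(X))=\cM(\gamma X)$.
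\item $\cM(X)$ commutes with $\cM(Y)$ whenever $X$ and $Y$ are spacelike.
\item Each bump flow is implemented by a strongly continuous one-parameter unitary group whose generator is bounded below.
\end{itemize}
\end{defn}

The sets $X$ and $Y$ may be disconnected, and $\cM(X\cup Y)$ may be larger than $\cM(X)\vee\cM(Y)$.

Let $\widetilde K$ be the ultraproduct of the vacuum Hilbert spaces.
Let $K\subset\widetilde K$ be the closure of the space of vectors $(\xi_n)$ with $\sup_n\|D_n\xi_n\|<\infty$, and let $\Omega:=(\Omega_n)\in K$.
A bounded sequence of operators $x=(x_n)$ acts on $\widetilde K$, and we write $\hat x\in B(K)$ for its compression to $K$.
We call $x$ \emph{admissible} if both $x$ and $x^*$ preserve $K$.
The admissible sequences form a $C^*$-algebra, on which $x\mapsto\hat x$ is a representation.

By (E1), the sequences $(U_n(\gamma))$ are admissible, and they define a strongly continuous projective representation $U$ of $\Conf$ on $K$.
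We set
\[
\cM(X):=\big\{\hat x\;:\;x\text{ admissible, and }x_n\in\cA_n(X_0)\text{ for all }n,\text{ for some open }X_0\Subset X\big\}''.
\]

\begin{lem}\label{lem: system}
$(K,U,\cM)$ is a covariant system.
\end{lem}

\begin{proof}
The first two conditions are inherited from the nets $\cA_n$.
By (E1), the matrix coefficients $t\mapsto\langle\xi_n,e^{itT_n(f)}\xi_n\rangle$ of a vector of $K$ converge along $\cU$, locally uniformly in $t$.
The limiting group is therefore strongly continuous, and a lower bound on the spectrum which holds for all $n$ also holds in the limit.
The third condition now follows from (E2).
\end{proof}

For a bounded operator $x$ and an integer $j\ge1$, we define the time average
\[
x^{(j)}:=j\int_0^{1/j}\tau_t(x)\,dt.
\]
It satisfies $\|[D,x^{(j)}]\|\le2j\|x\|$, and $x^{(j)}\to x$ strongly as $j\to\infty$.

\begin{lem}\label{lem: hat}
Let $x=(x_n)$ be any bounded sequence.
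Then $(x_n^{(j)})$ is admissible, and it acts on $K$ as $\hat x^{(j)}$.
If $X_0\Subset X$ and $x_n\in\cA_n(X_0)$ for all large $n$, then $\hat x\in\cM(X)$.
\end{lem}

\begin{proof}
Admissibility follows from the bound on $[D_n,x_n^{(j)}]$.
If $\|D_n\xi_n\|$ and $\|D_n\eta_n\|$ are bounded, then the functions $t\mapsto\langle\eta_n,\tau_t(x_n)\xi_n\rangle$ are uniformly Lipschitz.
We may thus exchange the integral over $t$ with the limit along $\cU$, which gives the first claim.
In the situation of the second claim, $\hat x^{(j)}\in\cM(X)$ for large $j$, and we let $j\to\infty$.
\end{proof}

Let $H_0\subset K$ be the closure of $\big(\bigvee_O\cM(O)\big)\Omega$, where $O$ runs over all diamonds. Let $\cA_\cU(O)$ be the restriction of $\cM(O)$ to $H_0$.

\begin{prop}\label{prop: limit net}
If $\gap(\cA_n)\ge\eps>0$ for all $n$, then $\cA_\cU$ is a net, and $\gap(\cA_\cU)\ge\eps$.
\end{prop}

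\begin{proof}
The group $\Conf$ is generated by the elements which fix some diamond pointwise.
By Haag duality in $\cA_n$, each of these is implemented in some $\cM(O)$. So $H_0$ is invariant under $U$.
The representations of $\Mob_2$ converge to a unitary representation which fixes $\Omega$.
As in Lemma~\ref{lem: system}, we have $L_0,\bar L_0\ge0$, and $D\ge\eps$ on $\Omega^\perp$.
In particular, the only fixed vectors are the multiples of $\Omega$.
The remaining axioms hold by construction.
\end{proof}

At this stage we do not even know that $H_0$ is separable.
Showing that $\cA_\cU$ is split will occupy the next three sections.

\section{Observables localised in a diamond and a point}\label{sec: point}

Let $(K,U,\cM)$ be a covariant system. For a diamond $O$ and a point $p\in\cE$, we set
\[
\cM(O,p):=\bigcap_{N\ni p}\cM(O\cup N),
\]
where $N$ runs over the diamonds containing $p$. These algebras increase with $O$, and they satisfy $\alpha_\gamma(\cM(O,p))=\cM(\gamma O,\gamma p)$.

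We recall the Borchers--Arveson theorem \cite[Thm. 3.2.46]{BR87}, \cite[Thm. 8.4.3]{Pe79}.
Let $\beta_s$ be a one-parameter automorphism group of a von Neumann algebra $\cY$, implemented by a strongly continuous unitary group whose generator is bounded below.
Then $\beta_s=\Ad V(s)$ for a one-parameter group of unitaries $V(s)\in\cY$ with positive generator.
Among these groups there is a unique one with minimal generator.
It depends only on the pair $(\cY,\beta)$, and we call it the \emph{canonical implementation}.
In particular, $\beta$ is trivial if $\cY$ is abelian.

\begin{thm}\label{thm: point}
Let $G$ be a diamond, let $p\in G$, and let $O\Subset G'$.
Then every bump flow in $G$ fixes $\cM(O,p)$ pointwise.
\end{thm}

\begin{proof}
Let $\varphi_s$ be a bump flow in $G$, and put $\beta_s:=\alpha_{\varphi_s}$. For each diamond $O\Subset G'$, consider the algebra
\[
\cY(O):=\bigvee_{s\in\bbR}\cM(O,\varphi_s(p)).
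\]
It is invariant under $\beta$, because $\varphi_s$ fixes $O$.
Let $V_O(s)\in\cY(O)$ be the canonical implementation of $\beta$ on $\cY(O)$.

\emph{Step 1: If $O_1,O_2\Subset G'$ are spacelike, then $\cY(O_1)$ and $\cY(O_2)$ commute.}
Let $q_1,q_2\in G$ be spacelike.
They have spacelike neighbourhoods $N_1,N_2\subset G$, and then $O_1\cup N_1$ is spacelike to $O_2\cup N_2$.
So $\cM(O_1,q_1)$ commutes with $\cM(O_2,q_2)$.

Now let $q_1,q_2$ lie on the orbit of $p$, which is contained in a light ray.
Using bump flows in $G$, we find $\gamma_k\to\id$ in $\Conf$ which fix $G'$ pointwise, and such that $\gamma_k(q_2)$ is spacelike to $q_1$.
Each $x\in\cM(O_2,q_2)$ is the strong limit of the operators $\alpha_{\gamma_k}(x)\in\cM(O_2,\gamma_k(q_2))$.
Hence $x$ commutes with $\cM(O_1,q_1)$.

\emph{Step 2: The group $V_O$ does not depend on $O$.}
Let $O=I\times J\Subset G'$, and let $\psi_r$ be a bump flow in $G'$ which moves only one of the four endpoints of $I$ and $J$.
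The diamonds $O_r:=\psi_r(O)$ are then totally ordered by inclusion.
Since $\psi_r$ commutes with $\varphi_s$, the isomorphism $\alpha_{\psi_r}:\cY(O_{r'})\to\cY(O_{r+r'})$ intertwines the actions of $\beta$. Therefore
\begin{equation}\label{eq: V covariant}
\alpha_{\psi_r}\big(V_{O_{r'}}(s)\big)=V_{O_{r+r'}}(s).
\end{equation}
If $O_r\subset O_{r'}$, then $\Ad V_{O_{r'}}(s')$ and $\Ad V_{O_r}(s')$ agree on $\cY(O_r)$, as both are equal to $\beta_{s'}$.
The second of these fixes $V_{O_r}(s)$, and hence so does the first.
It follows that
\[
\mathcal Z:=\{V_{O_r}(s):r,s\in\bbR\}''
\]
is abelian.
By \eqref{eq: V covariant}, the bump flow $\psi_r$ preserves $\mathcal Z$.
By the Borchers--Arveson theorem it acts trivially on $\mathcal Z$, and so $V_{O_r}=V_O$.
Any two diamonds $O_1,O_2\Subset G'$ can be enlarged to a common diamond by finitely many moves of this kind. This completes Step 2.

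\emph{Step 3.}
Given $O\Subset G'$, pick $O_1\Subset G'$ spacelike to $O$.
By Step 2 we have $V_O(s)=V_{O_1}(s)\in\cY(O_1)$.
By Step 1, this unitary commutes with $\cY(O)$.
Since it implements $\beta_s$ on $\cY(O)$, the action of $\beta$ on $\cY(O)$ is trivial.
\end{proof}

Applied to ultraproducts, the theorem yields a uniform estimate. No gap is needed here.

\begin{cor}\label{cor: Liouville}
Fix $C,\delta>0$, a diamond $O$, and a point $p\in O'$.
Let $\gamma\in\Conf$ be a finite product of elements of bump flows in $O'$.
Then there is a diamond $N\ni p$ such that
\[
|\omega(\alpha_\gamma(z))-\omega(z)|\le\delta\|z\|\qquad\forall z\in\cA(O)\vee\cA(N),
\]
for every net $\cA$ on a separable Hilbert space with $c+\bar c\le C$.
\end{cor}

\begin{proof}
Otherwise, we find nets $\cA_n$, diamonds $N_n$ shrinking to $p$, and contractions $z_n\in\cA_n(O\cup N_n)$ with $|\omega(\alpha_\gamma(z_n))-\omega(z_n)|>\delta$.
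Choose a diamond $G\Subset O'$ which contains $p$, and which is so large that the given flows are bump flows in $G$.
Choose $O_1$ with $O\Subset O_1\Subset G'$.
By Lemma~\ref{lem: hat}, we have $\hat z\in\cM(O_1,p)$, so $\alpha_\gamma(\hat z)=\hat z$ by Theorem~\ref{thm: point}.
On the other hand, $\Omega$ and $U(\gamma)^*\Omega$ lie in $K$, and so
\[
|\omega(\alpha_\gamma(\hat z))-\omega(\hat z)|=\lim_\cU|\omega(\alpha_\gamma(z_n))-\omega(z_n)|\ge\delta.
\]
This is a contradiction.
\end{proof}

\section{The energy of a purification}\label{sec: energy}

Let $\cA$ be a net on a separable Hilbert space, let $O=I\times J$ be a diamond, and write $\Delta=\Delta_O$.
For a matrix algebra $F$, let $L^2(F)$ denote $F$ with its Hilbert--Schmidt inner product.
The algebra $\cA(O)\otimes F$ is in standard form on $H_0\otimes L^2(F)$.
Its natural cone is the closure of
\begin{equation}\label{eq: cone}
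\Delta^{1/4}\,(\cA(O)\otimes F)_+\,(\Omega\otimes1).
\end{equation}
Here and below, operators on $H_0$ act on the first tensor factor.

Each normal state $\phi$ of $\cA(O)\otimes F$ is induced by a unique vector $\xi_\phi$ of the natural cone, which we call its \emph{canonical purification}.
These vectors satisfy $\|\xi_\phi-\xi_{\phi'}\|^2\le\|\phi-\phi'\|$ \cite{Ha75}.
Writing $\sigma_t:=\Ad\Delta^{it}$, and noting that $\Delta^{it}$ preserves the cone, we get
\begin{equation}\label{eq: PS}
\|\Delta^{it}\xi_\phi-\xi_\phi\|^2\le\|\phi\circ(\sigma_t\otimes\id)-\phi\|.
\end{equation}

For each of the four endpoints of $I$ and $J$, fix an increasing M\"obius coordinate $x$ in which that endpoint is at infinity, and in which the interval becomes $(0,\infty)$ or $(-\infty,0)$.
We call the four resulting translation generators $P\ge0$ the \emph{momenta} of $O$.
The four groups of translations generate $\Mob_2$.
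If the interval is $(0,\infty)$, then $\Ad e^{isP}$ maps $\cA(O)$ into itself for $s\ge0$, and \cite{Bo92}
\begin{equation}\label{eq: Borchers}
\Delta^{it}e^{isP}\Delta^{-it}=\exp(ie^{-2\pi t}sP).
\end{equation}
If it is $(-\infty,0)$, the same holds with $s\le0$, and with $e^{2\pi t}$ in place of $e^{-2\pi t}$.
The two cases are mirror images, and we write out the proofs in the first one.

\subsection{Comparing purifications}

We first show that the canonical purification has at most twice the momentum of any other.
The proof combines an identity from \cite{BDL07} with the Beurling--Deny argument from the theory of non-commutative Dirichlet forms \cite{Ci97}.

\begin{lem}\label{lem: Kato}
Let $P$ be a momentum of $O$. Let $\Psi\in H_0\otimes L^2(F)$ be a unit vector, and let $\phi$ be the state it induces on $\cA(O)\otimes F$. Then, for all $s>0$,
\[
\langle\xi_\phi,(1-e^{-sP})\xi_\phi\rangle\le2\,\langle\Psi,(1-e^{-sP})\Psi\rangle.
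\]
\end{lem}

\begin{proof}
Put $S:=e^{-sP}$. For $x\in\cA(O)$, consider the functions
\[
z\mapsto\Delta^{iz}\,(e^{isP}xe^{-isP})\Omega\qquad\text{and}\qquad z\mapsto\exp(ie^{-2\pi z}sP)\,\Delta^{iz}x\Omega.
\]
Both are continuous on the strip $-\frac12\le\operatorname{Im}z\le0$ and holomorphic in its interior. By \eqref{eq: Borchers}, they agree on $\bbR$.
Evaluating at $z=-i/4$ gives
\[
S\,\Delta^{1/4}x\Omega=\Delta^{1/4}\,(e^{isP}xe^{-isP})\Omega.
\]
By \eqref{eq: cone}, $S$ preserves the natural cone for every matrix algebra, and in particular for $F$ and for $F\otimes M_2(\bbC)$.
It therefore commutes with the modular conjugation.

Identify $H_0\otimes L^2(F)$ with the non-commutative $L^2$-space of $\cA(O)\otimes F$.
The modular conjugation becomes $\Psi\mapsto\Psi^*$, and $\xi_\phi=|\Psi^*|$.
By the polar decomposition, the two matrices
\[
X_\pm:=\begin{pmatrix}|\Psi^*|&\pm\Psi\\ \pm\Psi^*&|\Psi|\end{pmatrix}
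\]
lie in the natural cone for $F\otimes M_2(\bbC)$. Inner products of vectors in that cone are non-negative, so
\[
0\le\langle X_+,SX_-\rangle=\langle\xi_\phi,S\xi_\phi\rangle+\big\langle|\Psi|,S|\Psi|\big\rangle-2\langle\Psi,S\Psi\rangle.
\]
The middle term is at most $1$, and the result follows.
\end{proof}

\subsection{Purifying the vacuum}

We now bound the momenta of the canonical purification of the vacuum.
By Lemma~\ref{lem: Kato}, it is enough to exhibit one purification of small momentum for each $P$.
We get it by using a diffeomorphism to redshift the region where $F$ is localised.

\begin{prop}\label{prop: energy}
Let $N\Subset O'$. There is a constant $B$, depending only on $O$ and $N$, with the following property.
Let $F\subset\cA(N)$ be a unital matrix subalgebra, and let $\phi$ be the state $x\otimes y\mapsto\omega(xy)$ of $\cA(O)\otimes F$. Then
\[
\langle\xi_\phi,P\xi_\phi\rangle\le B\,(c+\bar c)
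\]
for each of the four momenta $P$ of $O$.
\end{prop}

\begin{proof}
Say that $P$ translates a coordinate $x$ in which $I=(0,\infty)$.
The corresponding interval $I_N$ of $N$ has compact closure in $(-\infty,0)$.

Choose a smooth function $\chi_0:\bbR\to[0,1]$ which vanishes near the closure of $I_N$, and which is equal to $1$ outside a compact subset of $(-\infty,0)$.
For $\lambda>1$, put
\[
\chi_\lambda:=\lambda^{-1/2}+(1-\lambda^{-1/2})\chi_0+b.
\]
Here $b$ is supported to the left of the support of $1-\chi_0$. It rises from $0$ to $1$ along a fixed profile, stays at $1$ for some length $\ell$, and returns to $0$ along a fixed profile.
For large $\lambda$, we can choose $\ell$ so that $\int(\chi_\lambda^{-2}-1)\,dx=0$. Then
\[
\gamma_\lambda(x):=x+\int_{-\infty}^x(\chi_\lambda^{-2}-1)
\]
is a diffeomorphism with compact support in $(-\infty,0)$, and it is affine of slope $\lambda$ on a fixed neighbourhood of the closure of $I_N$.
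The unitary $U_\lambda:=U(\gamma_\lambda)$ commutes with $\cA(O)$.
The integral $\int(\chi_\lambda')^2$ is bounded independently of $\lambda$ and $\ell$, so (E3) gives
\begin{equation}\label{eq: cost}
\langle U_\lambda\Omega,PU_\lambda\Omega\rangle\le B_0\,c,
\end{equation}
where $B_0$ depends only on $O$ and $N$.

Let $e_{ij}$ be matrix units for $F$, and define isometries $V_r:H_0\to H_0\otimes L^2(F)$ by
\[
V_r\eta:=\sum_i\big(e^{irP}e_{1i}e^{-irP}\big)\eta\otimes e_{i1}.
\]
The vector $V_0\Omega$ induces the state $\phi$, and hence so does $\Psi_\lambda:=U_\lambda V_0\Omega$.

Fix $r\in\bbR$. For large $\lambda$, we have $\gamma_\lambda^{-1}(\gamma_\lambda(x)+r)=x+r/\lambda$ on $I_N$.
The unitary $W:=U_\lambda^*e^{irP}U_\lambda$ therefore satisfies $WV_0=V_{r/\lambda}W$, and
\begin{equation}\label{eq: redshift}
\|(e^{irP}-1)\Psi_\lambda\|=\|V_{r/\lambda}W\Omega-V_0\Omega\|\le\|(e^{irP}-1)U_\lambda\Omega\|+\|(V_{r/\lambda}-V_0)\Omega\|.
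\end{equation}
The last term tends to $0$ as $\lambda\to\infty$.
For any vector $\Psi$, the Poisson formula reads
\[
\langle\Psi,(1-e^{-sP})\Psi\rangle=\frac1{2\pi}\int\|(e^{irP}-1)\Psi\|^2\,\frac{s\,dr}{s^2+r^2}.
\]
By \eqref{eq: redshift}, dominated convergence, and \eqref{eq: cost}, we obtain
\[
\limsup_{\lambda\to\infty}\,\langle\Psi_\lambda,(1-e^{-sP})\Psi_\lambda\rangle
\le\sup_\lambda\,\langle U_\lambda\Omega,(1-e^{-sP})U_\lambda\Omega\rangle\le sB_0c.
\]
Lemma~\ref{lem: Kato} now gives $\langle\xi_\phi,(1-e^{-sP})\xi_\phi\rangle\le2sB_0c$.
We divide by $s$, and let $s\to0$.
\end{proof}

\section{The uniform split property}\label{sec: split}

\begin{thm}\label{thm: uniform split}
Fix $C,\eps,\delta>0$, a diamond $O$, and a point $p\in O'$.
There is a diamond $N\Subset O'$ containing $p$ with the following property.
Every hyperfinite net $\cA$ with $c+\bar c\le C$ and $\gap(\cA)\ge\eps$ is split, and satisfies
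\[
\|\omega-\omega\otimes\omega\|\le\delta\qquad\text{on }\cA(O)\otimes\cA(N).
\]
\end{thm}

\begin{proof}
We may assume that $\delta<2$.
We claim that $N$ can be chosen so that the inequality holds on $\cA(O)\otimes F$, for all such nets $\cA$ and all unital matrix subalgebras $F\subset\cA(N)$.

Suppose not. Then there are nets $\cA_n$, diamonds $N_n\Subset O'$ decreasing to $p$, and matrix algebras $F_n\subset\cA_n(N_n)$ such that the states $\phi_n:x\otimes y\mapsto\omega(xy)$ of $\cA_n(O)\otimes F_n$ satisfy
\begin{equation}\label{eq: bad}
\|\phi_n-\omega\otimes\omega\|>\delta.
\end{equation}
Let $\xi_n$ be their canonical purifications. We omit the index $n$ from $\Delta$, $P$, $D$ and $U$.

\emph{Step 1: The vectors $\xi_n$ are asymptotically invariant under the modular group.}
Fix $t\in\bbR$.
The functions $k$ and $\bar k$ of \eqref{eq: BW} have no zeros on the two intervals that define $O'$.
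So if $\chi$ is a cutoff function supported in the first of these intervals, then $\chi^2k=\pm(\chi\sqrt{|k|})^2$ generates a bump flow in $O'$, up to the direction of time. The same goes for $\bar k$.
Choose the cutoffs to be $1$ near the trajectory of $p$ during time $|t|$.
This yields a product $\gamma$ of two elements of bump flows in $O'$ which agrees with $\Lambda_O(-t)$ near $p$.

The transformation $\Lambda_O(t)\gamma$ agrees with $\Lambda_O(t)$ on $O$, and for large $n$ it is the identity on $N_n$.
It therefore acts on $\cA_n(O)\vee F_n\cong\cA_n(O)\otimes F_n$ as $\sigma_t\otimes\id$.
The vacuum is invariant under $\Lambda_O(t)$, so $\phi_n\circ(\sigma_t\otimes\id)$ is the restriction of $\omega\circ\alpha_\gamma$.
By Corollary~\ref{cor: Liouville} and \eqref{eq: PS},
\begin{equation}\label{eq: modular invariance}
\|\Delta^{it}\xi_n-\xi_n\|\to0.
\end{equation}

\emph{Step 2: They are asymptotically invariant under $\Mob_2$.}
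Let $P$ be a momentum of $O$.
By Proposition~\ref{prop: energy}, applied with $N=N_1$, we have $\langle\xi_n,P\xi_n\rangle\le BC$.
Using \eqref{eq: Borchers} and the inequality $|e^{ia}-1|^2\le2|a|$, we get
\[
\|e^{isP}\xi_n-\xi_n\|\le2\,\|\Delta^{it}\xi_n-\xi_n\|+\big(2|s|\,e^{-2\pi|t|}BC\big)^{1/2}
\]
for all $t$ of the appropriate sign.
Let $n\to\infty$ using \eqref{eq: modular invariance}, and then let $|t|\to\infty$. This shows that $\|e^{isP}\xi_n-\xi_n\|\to0$, as in Mautner's lemma.
The elements $g\in\Mob_2$ for which $\|U(g)\xi_n-\xi_n\|\to0$ form a subgroup.
It contains the four groups of translations, so it is all of $\Mob_2$.

\emph{Step 3: They are asymptotically product vectors.}
Let $\Omega\otimes\eta_n$ be the projection of $\xi_n$ onto $\Omega\otimes L^2(F_n)$.
For $a\ge\eps$, the average of $|e^{ita}-1|^2$ over $t\in[0,2/\eps]$ is at least $1$. Since $\gap(\cA_n)\ge\eps$, it follows that
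\[
\|\xi_n-\Omega\otimes\eta_n\|^2\le\frac\eps2\int_0^{2/\eps}\|e^{itD}\xi_n-\xi_n\|^2\,dt.
\]
The right-hand side tends to $0$, by Step 2 and dominated convergence.
Hence $\|\phi_n-\omega\otimes\rho_n\|\to0$, where $\rho_n$ is the functional induced by $\eta_n$.
Restricting to $F_n$ gives $\|\omega|_{F_n}-\rho_n\|\to0$.
This contradicts \eqref{eq: bad}, and proves the claim.

Now let $\cA$ be as in the statement, and let $F_1\subset F_2\subset\cdots$ be matrix algebras which generate $\cA(N)$.
By the claim, $\omega$ and $\omega\otimes\omega$ are at distance at most $\delta<2$ on the $C^*$-inductive limit of the algebras $\cA(O)\otimes F_k$.
So $\cA$ is split, by Lemma~\ref{lem: criterion}.
Both states are then normal on $\cA(O)\otimes\cA(N)$, and the inequality extends to that algebra by the Kaplansky density theorem.
\end{proof}

\begin{cor}\label{cor: closed}
If $\cA_n\in\fM(C,\eps)$ for all $n$, then $\cA_\cU\in\fM(C,\eps)$. The central charges of $\cA_\cU$ are $\lim_\cU c_n$ and $\lim_\cU\bar c_n$.
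\end{cor}

\begin{proof}
The nets $\cA_n$ are hyperfinite by Lemma~\ref{lem: split compact}.
Take $O$ and $N$ as in Theorem~\ref{thm: uniform split}, with $\delta=1$.
Let $\mathfrak a$ and $\mathfrak b$ be the $*$-algebras of admissible sequences used to define $\cM(O)$ and $\cM(N)$.
Let $\mathfrak c\subset\prod_n\big(\cA_n(O)\otimes\cA_n(N)\big)$ be the $C^*$-algebra that they generate.
The states $\lim_\cU\omega$ and $\lim_\cU\omega\otimes\omega$ of $\mathfrak c$ are at distance at most $1$, so they are not disjoint.
On $\mathfrak a\odot\mathfrak b$, they are the pullbacks of the states $\omega$ and $\omega\otimes\omega$ of the net $\cA_\cU$.
Lemma~\ref{lem: criterion} applies to the images of $\mathfrak a$ and $\mathfrak b$, and shows that $\cA_\cU$ is split.
Its gap is at least $\eps$ by Proposition~\ref{prop: limit net}.

Let $f(u):=2\cos2u$, so that $T(f)=L_2+L_{-2}$ and $\|T(f)\Omega\|^2=c/2$.
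The fourth vacuum moment of $T(f)$ is a polynomial in $c$. Thus
\[
\omega(e^{itT_n(f)})=1-c_nt^2/4+O(|t|^3)
\]
uniformly in $n$. Passing to the limit gives $c=\lim_\cU c_n$. The same argument applies to $\bar c$.
\end{proof}

\section{The moduli space}\label{sec: moduli}

\subsection{The metric}

Fix the diamond $O_*:=(-\frac\pi2,\frac\pi2)^2$ and a countable dense subgroup $\Gamma\subset\Conf$.
For a split net $\cA$, let $X_\cA$ be the set of self-adjoint elements of $\cA(O_*)$ of norm at most one.
With the weak topology, it is compact and metrisable.
To each finite list $\lambda=(\gamma_1,j_1,\ldots,\gamma_m,j_m)$, with $\gamma_i\in\Gamma$ and $j_i\ge1$, we associate the \emph{correlation function}
\[
W^\cA_\lambda:X_\cA^m\to\bbC,\qquad
W^\cA_\lambda(x_1,\ldots,x_m):=\omega\big(\alpha_{\gamma_1}(x_1^{(j_1)})\cdots\alpha_{\gamma_m}(x_m^{(j_m)})\big).
\]

These functions are continuous.
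Indeed, $x\mapsto x^{(j)}\Omega$ is norm continuous on $X_\cA$, by Lemma~\ref{lem: split compact} and the bound $\|Dx^{(j)}\Omega\|\le2j$.
All the $x^{(j)}$ lie in the algebra of one fixed diamond, for which $\Omega$ is separating. So $x\mapsto x^{(j)}$ is strongly continuous.

\begin{defn}\label{def: metric}
A \emph{correspondence} between split nets $\cA$ and $\cB$ is a subset $R\subset X_\cA\times X_\cB$ which projects onto both factors.
Its \emph{distortions} are the numbers
\[
\dis_\lambda(R):=\sup\big\{|W^\cA_\lambda(x_1,\ldots,x_m)-W^\cB_\lambda(y_1,\ldots,y_m)|\;:\;(x_i,y_i)\in R\big\}.
\]
We enumerate the lists as $\lambda_1,\lambda_2,\ldots$, and set
\[
d(\cA,\cB):=\inf_R\sum_{k\ge1}2^{-k}\dis_{\lambda_k}(R).
\]
\end{defn}

Thus $\cA_n\to\cA$ means that every observable in $X_{\cA_n}$ is matched with one in $X_\cA$, and conversely, in such a way that each correlation function converges uniformly.

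\begin{lem}\label{lem: metric}
The function $d$ is a metric on the set of isomorphism classes of split nets.
\end{lem}

\begin{proof}
Symmetry is clear, and the triangle inequality follows by composing correspondences.
Suppose that $d(\cA,\cB)=0$, and pick correspondences $R_n$ all of whose distortions tend to zero.
Let $R$ be the set of limit points of sequences $(x_n,y_n)\in R_n$.
By compactness $R$ is a correspondence, and by continuity its distortions vanish.

The formula
\[
\alpha_{\gamma_1}(x_1^{(j_1)})\cdots\alpha_{\gamma_m}(x_m^{(j_m)})\Omega\;\mapsto\;
\alpha_{\gamma_1}(y_1^{(j_1)})\cdots\alpha_{\gamma_m}(y_m^{(j_m)})\Omega,\qquad(x_i,y_i)\in R,
\]
then preserves inner products, and both families of vectors are total.
It defines a unitary $Z$ with $Z\Omega=\Omega$ and $Z\alpha_\gamma(x^{(j)})Z^*=\alpha_\gamma(y^{(j)})$.
Letting $j\to\infty$, we get $Z\alpha_\gamma(x)Z^*=\alpha_\gamma(y)$ for all $(x,y)\in R$ and $\gamma\in\Gamma$.
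In particular, $Z\cA(O_*)Z^*=\cB(O_*)$.
The operators $\alpha_\gamma(x)$ generate $B(H_0)$, so $Z$ intertwines the two projective representations of $\Gamma$.
By continuity it intertwines those of $\Conf$, and hence their unique unitary lifts on $\Mob_2$.
Since $\Conf$ acts transitively on diamonds, $Z$ is an isomorphism of nets.
\end{proof}

\subsection{Compactness}

\begin{thm}\label{thm: compact}
The metric space $(\fM(C,\eps),d)$ is compact, and the functions $c$ and $\bar c$ are continuous on it.
\end{thm}

\begin{proof}
Let $\cA_n\in\fM(C,\eps)$, let $\cU$ be a free ultrafilter, and put $\cA:=\cA_\cU$.
By Corollary~\ref{cor: closed}, we have $\cA\in\fM(C,\eps)$.
We will show that
\begin{equation}\label{eq: convergence}
\lim_\cU d(\cA_n,\cA)=0.
\end{equation}
This provides a convergent subsequence, and so proves compactness.
It also shows that if $\cA_n\to\cB$, then $\cB\cong\cA_\cU$ for every $\cU$.
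The continuity of $c$ and $\bar c$ then follows from Corollary~\ref{cor: closed}.

Let $x=(x_n)$ be any sequence with $x_n\in X_{\cA_n}$.
By Lemma~\ref{lem: hat} and \eqref{eq: continuity}, the operator $\hat x$ preserves $H_0$, and it restricts to an element of $X_\cA$ which we again denote $\hat x$.
The same lemma shows that, for any $m$ such sequences,
\begin{equation}\label{eq: W converges}
\lim_\cU W_\lambda^{\cA_n}(x_{1,n},\ldots,x_{m,n})=W^\cA_\lambda(\hat x_1,\ldots,\hat x_m).
\end{equation}
The elements $\hat x$ are dense in $X_\cA$. This follows from the Kaplansky density theorem, as self-adjoint contractions lift along surjections of $C^*$-algebras.

Fix $\delta>0$ and a finite set $\Lambda$ of lists. Consider the pseudometric
\[
\rho(x,y):=\max_j\|(x^{(j)}-y^{(j)})\Omega\|
\]
on $X_\cA$, where $j$ runs over the integers that occur in $\Lambda$. Define $\rho_n$ on $X_{\cA_n}$ by the same formula.
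By Lemma~\ref{lem: hat}, we have $\lim_\cU\rho_n(x_n,y_n)=\rho(\hat x,\hat y)$.
For $\lambda\in\Lambda$, the continuous function $W^\cA_\lambda$ is unchanged when its arguments are replaced by others at $\rho$-distance zero.
As $X_\cA$ is compact and $\rho$ is continuous, there is an $\eta>0$ such that these functions change by at most $\delta$ when each argument moves by at most $3\eta$.

Choose finitely many sequences $a^1,\ldots,a^k$ such that every point of $X_\cA$ is within $\eta$ of some $\hat a^i$, and put
\[
R_n:=\big\{(x,y)\in X_{\cA_n}\times X_\cA\;:\;\rho_n(x,a^i_n)\le2\eta\text{ and }\rho(y,\hat a^i)\le\eta\text{ for some }i\big\}.
\]
This set projects onto $X_\cA$.
For $\cU$-almost all $n$, it also projects onto $X_{\cA_n}$.
Otherwise, there would be a sequence $x$ with $\rho(\hat x,\hat a^i)\ge2\eta$ for all $i$.

For $\lambda\in\Lambda$, choose pairs $(x_{l,n},y_{l,n})\in R_n$ which attain $\dis_\lambda(R_n)$ up to $1/n$.
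Let $y_l:=\lim_\cU y_{l,n}\in X_\cA$.
Then $\rho(\hat x_l,y_l)\le3\eta$, and so \eqref{eq: W converges} gives
\[
\lim_\cU\dis_\lambda(R_n)=\big|W^\cA_\lambda(\hat x_1,\ldots,\hat x_m)-W^\cA_\lambda(y_1,\ldots,y_m)\big|\le\delta.
\]
All distortions are at most $2$, and $\delta$ and $\Lambda$ were arbitrary. This proves \eqref{eq: convergence}.
\end{proof}

\subsection{Counting light operators}

We finish with a uniform version of the compactness criterion of Haag and Swieca \cite{HS65}, from which Theorem~\ref{thm: C} follows.

\begin{thm}\label{thm: counting}
Fix $C,\eps>0$ and a diamond $O$.
\begin{enumerate}[i)]
\item For every $\delta>0$, the cardinality of a $\delta$-separated subset of
\[
\{e^{-D}x\Omega\;:\;x\in\cA(O),\ \|x\|\le1\}
\]
is bounded uniformly over $\cA\in\fM(C,\eps)$.
\item For all $E,K>0$, the size of a family $\Phi_1,\ldots,\Phi_n$ as in Theorem~\ref{thm: C} is bounded uniformly over $\cA\in\fM(C,\eps)$.
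\end{enumerate}
\end{thm}

\begin{proof}
(i) Otherwise, there are nets $\cA_n\in\fM(C,\eps)$ and contractions $x^1_n,\ldots,x^n_n\in\cA_n(O)$ whose images are $\delta$-separated.
Put $x^i_n:=0$ for $i>n$, and pick $O_1\Supset O$. By Lemma~\ref{lem: hat}, we have $\hat x^i\in\cM(O_1)$.
The self-adjoint operator $(e^{-D_n})$ maps $\widetilde K$ into $K$, so it vanishes on $K^\perp$.
Hence $(e^{-D_n}x^i_n\Omega_n)=e^{-D}\hat x^i\Omega$, and these vectors form an infinite $\delta$-separated set.
But $\cA_\cU$ is split by Corollary~\ref{cor: closed}, so they lie in a compact set by Lemma~\ref{lem: split compact}. This is a contradiction.

(ii) For $i\neq j$, the unit vector $(\Phi_i-\Phi_j)\Omega/\sqrt2$ has mean energy at most $2E$.
By Jensen's inequality,
\[
\|e^{-D}(\Phi_i-\Phi_j)\Omega\|\ge\sqrt2\,e^{-2E}.
\]
Let $R:=4\sqrt K\,e^{2E}$, and let $x_i:=R^{-1}\Phi_i\,1_{[-R,R]}(\Phi_i)$, which is a contraction in $\cA(O)$. Then
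\[
\|(\Phi_i-Rx_i)\Omega\|\le R^{-1}\|\Phi_i^2\Omega\|\le\tfrac14e^{-2E}.
\]
The vectors $e^{-D}x_i\Omega$ are therefore $e^{-2E}/(2R)$-separated, and (i) applies.
\end{proof}

\begin{rem}
Both hypotheses on the nets are needed.
Tensor powers of a fixed non-trivial net with a gap violate Theorem~\ref{thm: counting} while keeping that gap.
The free boson on a circle of large radius violates it with $c=\bar c=1$, since arbitrarily many of its vertex operators are then nearly unitary and have nearly zero dimension.
\end{rem}

\end{document}
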